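\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{Ex}{Example}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bm}{{\boldsymbol\mu}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}

\title{The quantum KdV hierarchy with dispersion and its spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the eigenvalue problem of the quantum KdV hierarchy to all orders in the dispersion parameter. More generally, we realize the quantum double ramification hierarchy of any semisimple cohomological field theory in the Heisenberg vertex algebra, and determine its eigenvalues by Bethe-type equations built from the $R$-matrix. It follows that the eigenvalues are shifted symmetric functions, as conjectured by van Ittersum, Ruzza and Zagier.
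\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum integrable hierarchy poses two problems: to construct commuting Hamiltonians, and to diagonalize them. For the dispersionless KdV hierarchy both are settled. The Hamiltonians appeared in \cite{Pog} and in symplectic field theory \cite{Eli,Ros}, and Dubrovin \cite{Dub} showed that their eigenvectors are Schur polynomials. Wang \cite{Wang} gave another treatment, with a quantum Hamiltonian structure coming from the Heisenberg vertex algebra. Theorems 1.3 and 1.5 of \cite{Wang} construct the Hamiltonians and compute the eigenvalues, and Blot \cite{Blot} later identified these Hamiltonians with those of a meromorphic differential hierarchy.

Much less is known in the presence of dispersion. Buryak and Rossi \cite{BR} attached commuting operators to every cohomological field theory (CohFT), and obtained in particular quantum KdV and quantum intermediate long wave (ILW) hierarchies. Ruzza and Yang \cite{RY} began the study of the spectrum of quantum KdV. Van Ittersum and Ruzza \cite{IR2} computed the eigenvalues to first order in the dispersion parameter. Following a suggestion of Zagier, they conjectured \cite{IR1,IR2} that every order is a shifted symmetric function of a prescribed weight. To our knowledge, first order is the best result so far.

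In this paper we compute the eigenvalues to all orders, in any rank and for every semisimple CohFT. The dispersionless KdV spectrum is the case of rank one with trivial $R$-matrix.

We first fix notation, with $\hbar=1$ throughout. Let $\h$ be a vector space with basis $e_1,\dots,e_N$ and a non-degenerate symmetric form $\eta$. Let $\mathcal A=\C[v^{\alpha,s}\colon 1\le\alpha\le N,\ s\ge0]$ with the derivation $\partial v^{\alpha,s}=v^{\alpha,s+1}$, and let $\mathcal F=\mathcal A/\partial\mathcal A$. As in \cite{Wang}, we identify $\mathcal A$ with the Heisenberg vertex algebra, where $v^\alpha(x)v^\beta(y)\sim\eta^{\alpha\beta}(x-y)^{-2}$. Wang's quantum Hamiltonian structure is
\[
\Big[\int f,\int g\Big]=\int g_{(0)}f .
\]

We represent it on the Fock space $\mathbb F=\C[p^\alpha_{-k}\colon k\ge1]$, where $[p^\alpha_k,p^\beta_l]=k\eta^{\alpha\beta}\delta_{k+l,0}$ and the zero modes $p_0^\alpha=c^\alpha$ are formal variables. Put $u^\alpha(x)=\sum_kp^\alpha_ke^{kx}$ and
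\[
B(t)=\frac1{4\sinh^2(t/2)}-\frac1{t^2},\qquad
\mathfrak B=\exp\Big(\frac12\sum_{\alpha,\beta,r,s}(-1)^sB^{(r+s)}(0)\,\eta^{\alpha\beta}\frac{\partial^2}{\partial v^{\alpha,r}\partial v^{\beta,s}}\Big).
\]
For $f\in\mathcal A$ define the field $f(x)=\no{(\mathfrak Bf)(u,u_x,\dots)}$, with the $p_k$, $k>0$, placed on the right. For $F=\int f$, let $\hat F$ be the constant Fourier coefficient of $f(x)$.

Let $\Omega_{g,n}\colon\h^{\otimes n}\to H^{\rm even}(\Mb_{g,n})$ be a CohFT with metric $\eta$ and unit $\one$. Let $\Omega^\eps$ be obtained by multiplying its part in $H^{2j}$ by $\eps^j$. The Buryak--Rossi operators are $\hat H_{\alpha,0}=\eta(e_\alpha,c)$ and, for $n\ge1$,
\begin{equation}\label{BR}
\hat H_{\alpha,n}=\sum_{2g+m\ge2}\frac1{m!}\sum_{\substack{a_1+\dots+a_m=0\\ \alpha_1,\dots,\alpha_m}}\Big(\int_{\mathrm{DR}_g(0,a_1,\dots,a_m)}\psi_1^{n-1}\,\Omega^\eps_{g,m+1}(e_\alpha,e_{\alpha_1},\dots,e_{\alpha_m})\Big)\no{p^{\alpha_1}_{a_1}\cdots p^{\alpha_m}_{a_m}}.
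\end{equation}
They commute \cite{BR}. The definition in \cite{BR} contains an additional total Hodge class $\Lambda(t)=\sum_jt^j\lambda_j$, which we absorb in $\Omega$. Quantum KdV is then the case $\Omega=\Lambda(1)$, and quantum ILW is the case $\Omega=\Lambda(1)\Lambda(\mu)$. In rank one we take $e_1=\one$ and $\eta=1$, and drop the index $\alpha$.

\begin{Prop}\label{dict}
The map $F\mapsto\hat F$ is an injective homomorphism of Lie algebras, and $\mathfrak B$ is an isomorphism from Wang's quantum Hamiltonian structure to that of Buryak and Rossi. The operators \eqref{BR} come from unique commuting elements $H_{\alpha,n}\in\mathcal F[[\eps]]$. In rank one these reduce to Wang's Hamiltonians at $\eps=0$, and for quantum KdV
\[
H_2=\int\Big(\frac{v^3}6+\frac\eps{24}vv_{xx}\Big).
\]
\end{Prop}

This answers the question at the end of \cite{Wang} about the two brackets. Its proof is Zhu's passage from the plane to the cylinder \cite{Zhu}, and an operator of the form $\mathfrak B$ already appears in \cite{IR1}.

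We turn to the spectrum. For a partition $\lambda$ put
\[
W_\lambda(z)=\sum_{i\ge1}e^{z(\lambda_i-i+\frac12)}=\sum_{k\ge0}Q_k(\lambda)z^{k-1},
\]
where the sum converges for $\operatorname{Re}z>0$ and is then expanded at $z=0$. Thus $Q_0=1$ and $Q_1=0$, and we set $Q_k=0$ for $k<0$. Polynomials in $Q_2,Q_3,\dots$ are called shifted symmetric functions.

Let $\varphi(\xi)=\sigma\xi+\chi(\xi)$, where $\sigma\ne0$ and $\chi$ is a formal series in some parameters, without constant term, whose coefficients are polynomials in $\xi$. We define
\begin{equation}\label{Wphi}
W_\lambda[\varphi](z)=\sum_{i\ge1}e^{z\varphi(\lambda_i-i+\frac12)}:=\sum_{m\ge0}\frac{z^m}{m!}\,\chi^m(\sigma^{-1}\partial_z)\,W_\lambda(\sigma z).
\end{equation}

Assume that $\Omega$ is semisimple. Take the $e_\alpha$ to be its idempotents, and choose $\sigma_\alpha$ with $\eta(e_\alpha,e_\alpha)=\sigma_\alpha^{-2}$. By Teleman's theorem \cite{Tel,Pan}, there is a series $R(z)\in 1+z\operatorname{End}(\h)[[z]]$ with $R(z)R^*(-z)=1$ and $\Omega=R.\Omega^0$. Here $\Omega^0$ is the degree zero part of $\Omega$, and the action is the unit-preserving one of \cite{PPZ}, with $R^{-1}(\psi)$ on the legs. For an $N$-tuple of partitions $\bl=(\lambda^1,\dots,\lambda^N)$, write
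\[
\mathbf W_\bl[\varphi]=\sum_\alpha\sigma_\alpha W_{\lambda^\alpha}[\varphi_\alpha]\,e_\alpha .
\]
Our main result is the following.

\begin{Th}\label{main}
Let $\Omega$ be a semisimple CohFT. For each $\bl$ there are unique $\varphi_\alpha\in\C[\xi][[c,\eps]]$, congruent to $\sigma_\alpha\xi$ modulo $(c,\eps)$, such that
\begin{equation}\label{bethe}
R(-\eps/z)\,\mathbf W_\bl[\varphi](z)=\frac{\one}z+c+O(z).
\end{equation}
The operators \eqref{BR} have a common eigenbasis $\Psi_\bl$ over $\C[[c,\eps]]$, deforming the products of Schur polynomials. Their eigenvalues are given by $\hat H_{\alpha,n}\Psi_\bl=\eta(e_\alpha,E_n(\bl))\Psi_\bl$, where
\[
\frac{\one}z+\sum_{n\ge0}E_n(\bl)z^n=R(-\eps/z)\,\mathbf W_\bl[\varphi](z).
\]
\end{Th}

By Mumford's formula, the $R$-matrix of $\Lambda(1)$ is the Stirling series (see \cite{Pan}). For quantum KdV the theorem therefore reads
\begin{equation}\label{kdv}
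\frac1z+\sum_{n\ge0}E_n(\lambda)z^n=\exp\Big(-\sum_{j\ge1}\frac{B_{2j}}{2j(2j-1)}\Big(\frac\eps z\Big)^{2j-1}\Big)\sum_{i\ge1}e^{z\varphi(\lambda_i-i+\frac12)},
\end{equation}
where $B_{2j}$ are the Bernoulli numbers. The shape of the left-hand side and the condition $E_0=c$ determine $\varphi$ by a triangular recursion. The numbers $\varphi(\lambda_i-i+\frac12)$ play the role of Bethe roots. For ILW, one multiplies by a second Stirling factor with $\mu\eps$ in place of $\eps$.

\begin{Cor}\label{shifted}
\begin{enumerate}
\item For every semisimple CohFT, the coefficient of $\eps^j$ in $E_n(\bl)$ is a polynomial in $c$ and the $Q_k(\lambda^\alpha)$. It is homogeneous of weight $n+1+j$, where $c$ has weight $1$ and $Q_k$ has weight $k$.
\item In rank one there are polynomials $f_{D,\nu}$ of degree at most $2D$, indexed by integers $D\ge0$ and partitions $\nu$, such that for $c=0$ and all $n\ge0$
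\[
E_n=\sum_{D,\nu}\eps^{D+|\nu|}f_{D,\nu}(n)\,Q_{n+1+D-\ell(\nu)}\prod_iQ_{\nu_i+1}.
\]
For quantum KdV their coefficients are rational.
\end{enumerate}
\end{Cor}

For quantum KdV, part (1) is the conjecture mentioned above. Part (2) is its refinement in \cite[Sect.\,1.4]{IR2}, with the stated degree $2D$ read as an upper bound (see Remark \ref{degree}). Their $E_k$ is our $E_{k+1}$. A construction of the conjectural polynomials $f_{D,\nu}$ was announced there as future work with Zagier.

Finally, shifted symmetry does not depend on a geometric origin of the Hamiltonians. The next theorem is proved inside the vertex algebra, independently of Theorem \ref{main}.

\begin{Th}\label{general}
In rank one, let $H_n\in\mathcal F[[\eps]]$, $n\ge0$, be any commuting family which reduces to Wang's Hamiltonians at $\eps=0$. Then every Taylor coefficient in $\eps$ of the eigenvalues of $\hat H_n$ is a polynomial in $c,Q_2,Q_3,\dots$. The same holds for the diagonal matrix elements, in the eigenbasis, of every field $f(x)$ with $f\in\mathcal A$.
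\end{Th}

\subsection*{Organization of the paper}
In Sect.\,\ref{S2} we prove Proposition \ref{dict} and construct the eigenbasis. In Sect.\,\ref{S3} we prove Theorem \ref{main} and Corollary \ref{shifted}. The main tools are the Virasoro constraints for $\PP$ \cite{OP} and Givental's formalism \cite{Giv}. Theorem \ref{general} is proved in Sect.\,\ref{S4}. In Sect.\,\ref{S5} we compare with other approaches and list what remains open.

\section{Heisenberg vertex algebra and quantum Hamiltonians}\label{S2}

\subsection{The Fock representation}
The operator $\mathfrak B$ inserts self-contractions with the propagator $B$. It is invertible, and it commutes with $\partial$ because the propagator depends only on the difference of the two points.

\begin{Lem}\label{ope}
Let $f,g\in\mathcal A$. The matrix elements of $f(x)g(y)$ converge for $\operatorname{Re}x<\operatorname{Re}y$ to rational functions of $e^x,e^y$, whose Laurent expansion at $x=y$ is given by
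\begin{equation}\label{OPE}
f(x)g(y)=\sum_{n\in\mathbb Z}(x-y)^{-n-1}(f_{(n)}g)(y).
\end{equation}
Moreover, $[f(y),\hat G]=(g_{(0)}f)(y)$ for $G=\int g$.
\end{Lem}

\begin{proof}
With $t=x-y$, the contraction of $u^\alpha(x)$ and $u^\beta(y)$ is
\[
\eta^{\alpha\beta}\sum_{k>0}ke^{kt}=\eta^{\alpha\beta}\big(t^{-2}+B(t)\big).
\]
Apply Wick's theorem to $f(x)g(y)$. The contractions between $f$ and $g$ with propagator $t^{-2}$ give $\sum_nt^{-n-1}f_{(n)}g$, by Wick's theorem in the Heisenberg vertex algebra \cite{Kac}. The contractions between $f$ and $g$ with propagator $B$, together with the self-contractions in $\mathfrak Bf$ and $\mathfrak Bg$, apply $\mathfrak B$ to this series. This proves \eqref{OPE}.

The products $f(y)g(x)$ and $g(x)f(y)$ continue to the same function, whose only poles are at $e^x=e^y$. Hence $[f(y),\hat G]$ is the difference of the integrals of this function over two circles on either side of $x=y$. This difference is the residue $(g_{(0)}f)(y)$.
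\end{proof}

\subsection{Quantum Hamiltonians}
Put $s(t)=2\sinh(t/2)/t$. We use two known facts about rank one at $\eps=0$. First \cite{Eli,Ros,BR}, the series $z^{-1}+\sum_nz^n\hat H_n$ is the constant Fourier coefficient of
\begin{equation}\label{eli}
\frac1{zs(z)}\no{\exp\big(zs(z\partial_x)u\big)}.
\end{equation}
Second \cite{Dub}, this series acts on the Schur polynomial $s_\lambda$ in the power sums $p_{-k}$ with eigenvalue $e^{cz}W_\lambda(z)$.

\begin{proof}[Proof of Proposition \ref{dict}]
Lemma \ref{ope} gives $[\hat F,\hat G]=\widehat{[F,G]}$.

A homogeneous differential polynomial of degree $m$ in $u$ corresponds to a symmetric tensor-valued polynomial in the momenta $a_1,\dots,a_m$. If its normally ordered constant Fourier coefficient is zero, this polynomial vanishes at all integer points with $\sum a_i=0$. It is then divisible by $\sum a_i$, so the differential polynomial is a total derivative. Since operators of different degrees are linearly independent, $F\mapsto\hat F$ is injective.

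Up to the rescaling $x\mapsto ix$, the Buryak--Rossi bracket is by definition the commutator of normally ordered constant Fourier coefficients. So $\mathfrak B$ intertwines the two brackets.

For dimension reasons, the coefficient of $\eps^j$ in \eqref{BR} involves only terms with $2g+m=n+1+j$. The double ramification cycle is polynomial in the $a_i$ \cite{Spe}. Hence \eqref{BR} comes from an element $H_{\alpha,n}\in\mathcal F[[\eps]]$, and these elements commute by injectivity.

Now let $N=1$. We have $zs(z\partial)v=\int_{-z/2}^{z/2}e^{t\partial}v\,dt$ and $B=-(\log s)''$. Therefore $\mathfrak B$ multiplies $\exp(zs(z\partial)v)$ by
\[
\exp\int_0^z(z-t)B(t)\,dt=\frac1{s(z)}.
\]
Define $S_{(n)}\in\mathcal A$ by
\[
\sum_{n\ge0}S_{(n)}z^n=\exp\int_0^ze^{t\partial}v\,dt=e^{z\partial/2}\exp(zs(z\partial)v).
\]
By \eqref{eli}, we get $H_n=\int S_{(n+1)}$ at $\eps=0$. These are Wang's Hamiltonians, by \cite[Lemma 3.3 and Theorem 3.4]{Wang}.

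For quantum KdV, $\hat H_2$ is the constant Fourier coefficient of
\[
\no{\frac{u^3}6+\frac\eps{24}uu_{xx}-\frac u{24}+\frac\eps{2880}},
\]
see \cite{BR} or \cite[Sect.\,2.1]{IR2}. The formula for $H_2$ follows from $B(0)=-1/12$ and $B''(0)=1/120$.
\end{proof}

Grade $\mathbb F$ by $\deg p^\alpha_{-k}=k$, and put $|\bl|=\sum_\alpha|\lambda^\alpha|$.

\begin{Lem}\label{basis}
In the setting of Theorem \ref{main} or Theorem \ref{general}, the Hamiltonians have a common eigenbasis $\Psi_\bl$ over $\C[[c,\eps]]$, with $\deg\Psi_\bl=|\bl|$. At $c=\eps=0$, the vector $\Psi_\bl$ is a product of Schur polynomials, and its eigenvalues are given by
\[
\frac\one z+\sum_nE_n(\bl)z^n=\sum_\alpha\sigma_\alpha W_{\lambda^\alpha}(\sigma_\alpha z)e_\alpha .
\]
\end{Lem}

\begin{proof}
We have $\Omega^0_{g,n}(e_\alpha,\dots,e_\alpha)=\sigma_\alpha^{2g-2}$, and $\Omega^0$ vanishes on mixed insertions. So at $\eps=0$ the operator $\hat H_{\alpha,n}$ is $\sigma_\alpha^{n-1}$ times the rank one operator in the variables $p^\alpha_k/\sigma_\alpha$. This gives the statement at $c=\eps=0$.

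The series $W_\lambda$ determines $\lambda$. Hence, on each graded piece of $\mathbb F$, some linear combination of the Hamiltonians has simple spectrum at $c=\eps=0$. By Hensel's lemma it is diagonalizable over $\C[[c,\eps]]$, and all the Hamiltonians preserve its eigenlines.
\end{proof}

\section{The eigenvalue problem}\label{S3}

In this section $E_n(\bl)$ denotes the eigenvalue given by Lemma \ref{basis}. We first show that these eigenvalues are the exponents in a twisted Gromov--Witten partition function of $\PP$. We then find equations satisfied by the exponents of the untwisted partition function, and transport these equations by the $R$-matrix.

\subsection{The Bethe equations}
We write $\h$-valued Laurent series in the form
\begin{equation}\label{X}
X(z)=\frac\one z+\sum_{k\ge0}x_k(-z)^{-k}+\sum_{k\ge0}w_kz^{k+1}.
\end{equation}
Let $A$ be a ring of formal power series. A \emph{point} over $A$ is a series \eqref{X} with $x_k,w_k\in\h\otimes A$, such that the $x_k$ have no constant terms and each monomial occurs in only finitely many $x_k$. Let $\mathcal L_\bl$ be the collection of points of the form $\mathbf W_\bl[\varphi]$, where each $\varphi_\alpha$ is as in \eqref{Wphi} with $\sigma=\sigma_\alpha$.

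\begin{Lem}\label{graph}
Equation \eqref{bethe} has a unique solution. Moreover, there are series $w^\bl_k(x)\in\h[[x]]$ such that a point lies on $\mathcal L_\bl$ if and only if $w_k=w^\bl_k(x)$ for all $k$.
\end{Lem}

\begin{proof}
Let $M\neq1$ be a monomial in the parameters, and let $\varphi_M\in\C[\xi]$ be its coefficient in $\varphi$. By \eqref{Wphi}, the coefficient of $M$ in $\sigma W_\lambda[\varphi]$ is
\[
\sigma z\,\varphi_M(\sigma^{-1}\partial_z)W_\lambda(\sigma z)
\]
plus terms involving only the $\varphi_{M'}$ for proper divisors $M'$ of $M$. For $\varphi_M=\xi^m$, the part of this expression with non-positive powers of $z$ is $(-1)^mm!(\sigma z)^{-m}$. This defines a linear bijection $\C[\xi]\to\C[z^{-1}]$.

Hence the coordinates $x_k$ of $\mathbf W_\bl[\varphi]$ can be prescribed arbitrarily, and they determine $\varphi$ recursively. Taking the components of the $x_k$ themselves as parameters gives a solution $\varphi(x)$, and we let $w^\bl_k(x)$ be the coordinates $w_k$ of $\mathbf W_\bl[\varphi(x)]$. The second claim follows by substitution and uniqueness. The same recursion solves \eqref{bethe}, since $R(-\eps/z)\equiv1$ modulo $\eps$.
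\end{proof}

\subsection{A twisted partition function}
Let $\omega\in H^2(\PP)$ be the point class, and put $\mathbb H=\h\otimes H^*(\PP)$. Write
\[
t(\psi)=\sum_{k\ge0}t_k\psi^k,\qquad t_k=x_k\otimes1+y_k\otimes\omega .
\]
Let $\st$ denote the stabilization of the source curve. We define
\[
Z_\Omega=\exp\sum_{g,d\ge0,\ n\ge1}\frac{q^d}{n!}\int_{[\Mb_{g,n}(\PP,d)]^{\rm vir}}\st^*\Omega^\eps_{g,n}\prod_{i=1}^n\ev_i^*t(\psi_i),
\]
where the $\h$-factors of $t$ are inserted in $\Omega^\eps$. In the unstable cases we set $\st^*\Omega^\eps_{0,1}=\eta(\one,\cdot)$ and $\st^*\Omega^\eps_{0,2}=\eta$. The dimension constraint determines the genus of each coefficient, so $Z_\Omega\in\C[[x,y,q,\eps]]$. We write $\doteq$ for equality up to an invertible factor in $\C[[q,\eps]]$.

The function $Z_{\Omega^0}$ is a product of $N$ copies of the partition function of $\PP$, with genus $g$ weighted by $\sigma_\alpha^{2g-2}$ in the $\alpha$-th copy. These weights are removed by the change of variables
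\[
x^\alpha_k\mapsto\sigma_\alpha^{k-1}x^\alpha_k,\qquad y_k^\alpha\mapsto\sigma_\alpha^ky_k^\alpha,\qquad q\mapsto q/\sigma_\alpha^2 .
\]
The formula for the stationary invariants \cite[Theorem 1]{OP} therefore reads
\begin{equation}\label{stat}
Z_{\Omega^0}\big|_{x=0}\doteq\sum_\bl q^{|\bl|}\prod_\alpha\Big(\frac{\dim\lambda^\alpha}{\sigma_\alpha^{|\lambda^\alpha|}\,|\lambda^\alpha|!}\Big)^2\exp\sum_k\eta\big(y_k,w_k^\bl(0)\big).
\end{equation}

The link between the Hamiltonians and the stationary theory of $\PP$ is known in the untwisted case \cite{Ros,BB}. We need its twisted form.

\begin{Lem}\label{degen}
There are invertible elements $m_\bl\in\C[[c,\eps]]$ such that, for $x_0=c$ and $x_1=x_2=\dots=0$,
\[
Z_\Omega\doteq\sum_\bl q^{|\bl|}m_\bl\exp\sum_k\eta\big(y_k,E_{k+1}(\bl)\big).
\]
\end{Lem}

\begin{proof}
Degenerate $\PP$ to a chain consisting of a cap, several tubes $(\PP,0,\infty)$ and another cap. The degeneration formula \cite{Li} holds at the level of virtual classes. By the splitting and unit axioms, $\st^*\Omega^\eps$ restricts to the product of the corresponding classes on the pieces, contracted with $\eta^{-1}$ at the new nodes. A node of contact order $k$ thus contributes $k\eta^{\alpha\beta}=[p^\alpha_k,p^\beta_{-k}]$. So in each degree the caps define a vector $|b\rangle$ and a covector $\langle a|$ of the Fock space, and each tube defines an operator. The insertions $\tau_0(c\otimes1)$ are distributed over all the pieces.

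Let $T$ be the operator of a tube with no other insertions. Degenerating a tube to two tubes gives $T^2=T$. At $c=\eps=0$, a connected component with $m$ relative points has virtual dimension $2g-2+m$, so only trivial cylinders contribute and $T$ is the identity. An idempotent congruent to the identity is the identity. Hence $T=1$.

Now add one insertion $\tau_k(e_\alpha\otimes\omega)$ to the tube. The components which do not carry it contribute $T=1$. Consider the component which carries it. By the rigidification lemma \cite[Lemma 2]{MP}, the class $\ev_1^*\omega\cap[\Mb]^{\rm vir}$ pushes forward to the virtual class of the rubber space. Its image in $\Mb_{g,m+1}$ is thus $\mathrm{DR}_g(0,a_1,\dots,a_m)$, with $a_i=0$ at the markings carrying $c$. In degree zero both classes equal $(-1)^g\lambda_g$.

Every irreducible source component of positive degree has a special point over each end of its target component. So $\st$ contracts only unmarked cylinders, and $\psi_1$ is pulled back from $\Mb_{g,m+1}$. Comparing with \eqref{BR}, the operator of this tube is $\hat H_{\alpha,k+1}$.

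Placing each insertion of $\omega$ on its own tube, we obtain
\[
Z_\Omega\doteq\Big\langle a\Big|\,q^{\deg}\exp\sum_{\alpha,k}y^\alpha_k\hat H_{\alpha,k+1}\,\Big|b\Big\rangle .
\]
The factor hidden in $\doteq$ accounts for the connected curves without markings. Expanding in the basis $\Psi_\bl$ gives the stated formula. At $c=\eps=0$ the exponentials are distinct, hence linearly independent. Comparison with \eqref{stat} shows that each $m_\bl$ has a non-zero constant term.
\end{proof}

\subsection{Virasoro constraints}
Let $\mathcal O=\C[w][[x,\eps]]$ be the ring of formal series in the components of the $x_k$ and in $\eps$, with coefficients polynomial in the components of the $w_k$. We regard its elements as functions $\Phi(X)$ of the series \eqref{X}. They act on $\C[[x,y,q,\eps]]$ through
\[
w^\alpha_k=\sigma_\alpha^2\,\partial/\partial y^\alpha_k .
\]
This is an action of a commutative ring. Let $I_d\subset\mathcal O$ be the ideal of functions vanishing on $\mathcal L_\bl$ for all $|\bl|\le d$.

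\begin{Lem}\label{vir}
For every $\Phi\in I_d$ we have $\Phi Z_{\Omega^0}\equiv0$ modulo $q^{d+1}$.
\end{Lem}

\begin{proof}
Put $\tilde x_l=x_l-\delta_{l,1}\one$ and $(l)_r=l(l+1)\cdots(l+r-1)$. By \cite[Theorem 3]{OP}, the function $Z_{\Omega^0}$ is annihilated, for all $\alpha$ and all $m\ge-1$, by
\[
L^\alpha_m=\sum_{l\ge0}\Big((l)_{m+1}\tilde x^\alpha_l\frac\partial{\partial x^\alpha_{l+m}}+(l+1)_{m+1}y^\alpha_l\frac\partial{\partial y^\alpha_{l+m}}\Big)+\delta_{m,-1}\sigma_\alpha^{-2}x_0^\alpha y_0^\alpha+P^\alpha_m .
\]
Terms with a negative index are omitted. The remainder $P^\alpha_m$ is a quadratic expression in the $\tilde x^\alpha_l$ and the $\partial/\partial y^\alpha_l$. It belongs to $\mathcal O$, and we need nothing more about it.

For $m\ge0$ we have
\[
[L^\alpha_m,\tilde x^\alpha_{l+m}]=(l)_{m+1}\tilde x^\alpha_l,\qquad [L^\alpha_m,w^\alpha_l]=-(l+1)_{m+1}w^\alpha_{l+m},
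\]
and $L^\alpha_m$ commutes with the remaining coordinates. For $m=-1$ the same formulas hold, with $w^\alpha_{-1}=x^\alpha_0$. In terms of \eqref{X}, these relations say that $[L^\alpha_m,\Phi]=-\mathcal D^\alpha_m\Phi$, where $\mathcal D^\alpha_m$ is the derivation of $\mathcal O$ defined by
\[
\mathcal D^\alpha_mX(z)=z\,\partial_z^{m+1}X^\alpha(z)\,e_\alpha .
\]
From \eqref{Wphi} we get
\[
\frac d{d\tau}\Big|_{\tau=0}W_\lambda[\varphi+\tau\varphi^{m+1}]=z\,\partial_z^{m+1}W_\lambda[\varphi].
\]
So $\mathcal D^\alpha_m$ is tangent to each $\mathcal L_\bl$, and it preserves $I_d$.

We now work modulo $q^{d+1}$. We prove by induction on $M\ge1$ that, for every $\Phi\in I_d$, the series $\Phi Z_{\Omega^0}$ has no terms of degree less than $M$ in $x$. For $M=1$ this follows from \eqref{stat}, because $\Phi$ acts on the $\bl$-th exponential by the scalar $\Phi(0,w^\bl(0))$.

Assume the claim for $M$. The operator $K=L^\alpha_m+(m+1)!\,\partial/\partial x^\alpha_{m+1}$ does not lower the degree in $x$, and
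\[
(m+1)!\,\frac{\partial(\Phi Z_{\Omega^0})}{\partial x^\alpha_{m+1}}=K(\Phi Z_{\Omega^0})+(\mathcal D^\alpha_m\Phi)Z_{\Omega^0}.
\]
By the induction hypothesis, the right-hand side has no terms of degree less than $M$. This holds for all $\alpha$ and all $m\ge-1$, so $\Phi Z_{\Omega^0}$ has no terms of degree $M$.
\end{proof}

\subsection{Action of the $R$-matrix}
Let $G(z)\in1+\eps\operatorname{End}(\h)[z^{-1}][[\eps]]$. The substitution $\Phi(X)\mapsto\Phi(GX)$ is well defined on $\mathcal O$. Indeed, modulo a power of $\eps$, multiplication by $G$ shifts the powers of $z$ by a bounded amount. In particular, only finitely many $x_k$ acquire terms independent of $x$, and these terms are divisible by $\eps$.

\begin{Lem}\label{Rlem}
For every $\Phi\in I_d$ we have $\Phi\big(R(-\eps/z)^{-1}X\big)Z_\Omega\equiv0$ modulo $q^{d+1}$.
\end{Lem}

\begin{proof}
Equip $\mathbb H$ with the product $(\cdot,\cdot)$ of $\eta$ and the Poincar\'e pairing. Let $\nabla_k$ be the $\mathbb H$-valued gradient in $t_k$. Put
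\[
\tilde t(\psi)=t(\psi)-(\one\otimes1)\psi,\qquad \mathbf X(\psi)=\tilde t(\psi)+\sum_{k\ge0}\nabla_k(-\psi)^{-k-1}.
\]
The $\h\otimes1$ component of $\mathbf X(-1/z)$ is the operator series $X(z)$.

Write $r(\psi)=\log R(\eps\psi)=\sum_{m\ge1}r_m\psi^m$, so that $r_m^*=(-1)^{m+1}r_m$. The CohFTs $\Omega_s=e^{sr}.\Omega^0$ depend polynomially on $s$ at each order in $\eps$, and $\Omega_1=\Omega^\eps$. Let $\Theta$ be the Gromov--Witten CohFT of $\PP$. Let $Y_s$ be the ancestor partition function of $\Omega_s\otimes\Theta$, that is,
\[
Y_s=\exp\sum_{2g-2+n>0}\frac1{n!}\int_{\Mb_{g,n}}(\Omega_s\otimes\Theta)_{g,n}\big(t(\psi_1),\dots,t(\psi_n)\big).
\]

By the splitting and unit axioms for $\Theta$ and the projection formula, we have $\Omega_s\otimes\Theta=(e^{sr}\otimes1).(\Omega^0\otimes\Theta)$. The infinitesimal form of the $R$-matrix action \cite{Giv,FSZ} then gives $\partial_sY_s=\hat rY_s$, where
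\[
\hat r=\sum_{m\ge1}\Big(-\sum_{k\ge0}(r_m\tilde t_k,\nabla_{k+m})+\frac12\sum_{a+b=m-1}(-1)^b(r_m\nabla_b,\nabla_a)\Big).
\]
The commutators of the $m$-th summand with the coordinates are as follows. With $\tilde t_l$ it gives $-r_m\tilde t_{l-m}$ for $l\ge m$, and $(-1)^{m-1-l}r_m\nabla_{m-1-l}$ for $l<m$. With $\nabla_k$ it gives $(-1)^{m+1}r_m\nabla_{k+m}$. Hence
\begin{equation}\label{rX}
[\hat r,\mathbf X(\psi)]=-r(\psi)\mathbf X(\psi).
\end{equation}

Next we pass from ancestors to descendants. Define $S(\psi)\in\operatorname{End}H^*(\PP)[\psi^{-1}][[q]]$ by
\[
(S(\psi)\gamma,\gamma')=(\gamma,\gamma')+\sum_{d\ge1,\ k\ge0}q^d\psi^{-k-1}\langle\tau_k(\gamma)\tau_0(\gamma')\rangle_{0,d}.
\]
The comparison of $\psi_i$ with $\st^*\psi_i$ in \cite{KM} is an identity of cycles. For stable $(g,n)$ it gives
\[
\sum_dq^d\,\st_*\Big(\prod_i\psi_i^{k_i}\ev_i^*\gamma_i\cap[\Mb_{g,n}(\PP,d)]^{\rm vir}\Big)=\Theta_{g,n}\big([S(\psi_1)\psi_1^{k_1}\gamma_1]_+,\dots,[S(\psi_n)\psi_n^{k_n}\gamma_n]_+\big).
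\]
Multiply this by $\Omega_s$ and integrate. Then add the unstable terms, which involve the CohFT only through $\eta$ and $\one$. As in \cite[Sect.\,5]{Giv}, the result is
\[
Z_{\Omega^0}\doteq\mathcal SY_0,\qquad Z_\Omega\doteq\mathcal SY_1,
\]
where $\mathcal S$ is Givental's quantization of $(1\otimes S)^{-1}$. It is the substitution $\tilde t\mapsto[S\tilde t]_+$ followed by multiplication by the exponential of a quadratic form. It is congruent to $1$ modulo $q$, and it satisfies $\mathcal S^{-1}\mathbf X\mathcal S=S(\psi)^{-1}\mathbf X$.

Put $Z_s=\mathcal SY_s$ and $\rho=\mathcal S\hat r\mathcal S^{-1}$, so that $\partial_sZ_s=\rho Z_s$. The matrices $r$ and $S$ act on different tensor factors of $\mathbb H$, so they commute. Therefore \eqref{rX} gives $[\rho,\mathbf X]=-r\mathbf X$, and in particular
\[
[\rho,X(z)]=-r(-1/z)X(z).
\]
For $\Phi_s=\Phi(e^{-sr(-1/z)}X)$, the chain rule now gives $\partial_s\Phi_s=[\rho,\Phi_s]$. Hence
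\[
\partial_s(\Phi_sZ_s)=\rho\,(\Phi_sZ_s).
\]
The operator $\rho$ is $q$-linear and divisible by $\eps$, and $\Phi_0Z_0\equiv0$ modulo $q^{d+1}$ by Lemma \ref{vir}. Induction on the order in $\eps$ shows that $\Phi_sZ_s\equiv0$ modulo $q^{d+1}$ for all $s$. Taking $s=1$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For each $\bl$ consider the following point over $\C[[c,\eps]]$:
\[
X_\bl=R(-\eps/z)^{-1}\Big(\frac\one z+\sum_{n\ge0}E_n(\bl)z^n\Big).
\]
Fix $\bl$ and put $d=|\bl|$. The operators in $\mathcal O$ contain no derivatives in $x$, so we may restrict the identity of Lemma \ref{Rlem} to $x_0=c$, $x_1=x_2=\dots=0$. By Lemma \ref{degen}, for every $\Phi\in I_d$ we obtain
\[
\sum_{|\bm|=d}m_\bm\,\Phi(X_\bm)\exp\sum_k\eta\big(y_k,E_{k+1}(\bm)\big)=0.
\]
The exponents are distinct, so the exponentials are linearly independent over the domain $\C[[c,\eps]]$. Since $m_\bl$ is invertible, $\Phi(X_\bl)=0$.

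By Lemma \ref{basis}, at $c=\eps=0$ the point $X_\bl$ has coordinates $x=0$ and $w=w^\bl(0)$. So for each $\bm\ne\bl$ with $|\bm|\le d$, some component $\Phi_\bm$ of some $w_k-w^\bm_k(x)$ takes an invertible value at $X_\bl$. Let $\Phi_\bl$ be any component of any $w_k-w^\bl_k(x)$. The product $\prod_{|\bm|\le d}\Phi_\bm$ lies in $I_d$, and hence $\Phi_\bl(X_\bl)=0$.

By Lemma \ref{graph}, $X_\bl=\mathbf W_\bl[\varphi]$ for some $\varphi$. Since $E_0(\bl)=c$, this $\varphi$ solves \eqref{bethe}, and the solution is unique. \qed

\subsection{Shifted symmetric functions}

\begin{proof}[Proof of Corollary \ref{shifted}]
The linear bijection in the proof of Lemma \ref{graph} does not depend on $\lambda$. So we can solve \eqref{bethe} with the $Q_k(\lambda^\alpha)$, $k\ge2$, treated as indeterminates, and each coefficient of $\varphi$ is a polynomial in them. Give $\xi$ and $c$ weight $1$, give $z$ and $\eps$ weight $-1$, and give $Q_k$ weight $k$. Then \eqref{bethe} is homogeneous, and by uniqueness each $\varphi_\alpha$ has weight $1$. Thus $E_n$ has weight $n+1$, which proves (1).

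For (2), write $\varphi=\xi+\chi$. By homogeneity, each monomial of $\chi$ has the form
\[
\eps^{D+|\nu|}\,\xi^a\prod_iQ_{\nu_i+1},\qquad D=a+\ell(\nu)-1,\quad D+|\nu|\ge1 .
\]
If $\nu$ is empty, then $a=D+1$ and $D\ge1$. Otherwise $a\le D$. In both cases $D\ge0$ and $a\le2D$.

Now expand $R(-\eps/z)W_\lambda[\varphi]$ using \eqref{Wphi}. A term is the product of a monomial $(\eps/z)^b$ of $R$ and $m$ monomials of $\chi$, with data $(D_i,\nu^i,a_i)$. Put $D=b+\sum D_i$ and $a=\sum a_i$, and let $\nu$ be the union of the $\nu^i$. Up to a constant factor, the term is
\[
\eps^{D+|\nu|}\prod_iQ_{\nu_i+1}\cdot z^{m-b}\,\partial_z^aW_\lambda(z),\qquad a\le2D .
\]
The coefficient of $z^n$ in $z^{m-b}\partial_z^aW_\lambda$ is $e(e-1)\cdots(e-a+1)Q_{e+1}$, where
\[
e=n-m+b+a=n+D-\ell(\nu).
\]
The prefactor is a polynomial in $n$ of degree $a\le2D$. Only finitely many terms have given $D$ and $\nu$, so (2) follows. If $R$ has rational coefficients, the whole recursion is defined over $\mathbb Q$.
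\end{proof}

\begin{Ex}
For quantum KdV with $c=0$, the recursion gives
\[
\varphi=\xi+\frac\eps{12}\Big(\frac{\xi^2}2+Q_2\Big)+\frac{\eps^2}{144}\Big(\frac{5\xi^3}{12}+\frac{Q_2\xi}2+\frac{Q_3}2\Big)+O(\eps^3).
\]
Substituting in \eqref{kdv}, we find
\begin{align*}
E_n={}&Q_{n+1}+\frac\eps{24}\big((n-1)(n+2)Q_{n+2}+2Q_2Q_n\big)\\
&+\frac{\eps^2}{288}\Big(\frac{(n-1)(n+3)(3n^2+10n+4)}{12}Q_{n+3}\\
&\qquad\qquad+(n^2-2)Q_2Q_{n+1}+Q_3Q_n+Q_2^2Q_{n-1}\Big)+O(\eps^3).
\end{align*}
The first order term is the one proved in \cite{IR2}, and the second order term is the one conjectured there. The coefficient of $\eps^3$ in $E_2$ is
\[
\frac{161Q_6-109Q_2Q_4+77Q_3^2+5Q_2^3}{12960}.
\]
It involves the second Stirling coefficient, and it vanishes for $\lambda=\emptyset,(1),(2)$. This agrees with direct diagonalization, which gives $E_2-\eps/2880=0$, $\eps/12$ and $5\eps/12+\sqrt{1+\eps^2/16}$ for these three partitions.
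\end{Ex}

\begin{Rem}\label{degree}
For quantum KdV, let $\gamma_j$ be the coefficient of $\eps^jQ_{j+1}$ in $\varphi(0)$. Then $\gamma_1=1/12$, $\gamma_2=1/288$ and $\gamma_3=-109/51840$. In the proof above, $a=2D$ holds only if $b=0$ and each monomial of $\chi$ is $\eps\xi^2/24$ or $\gamma_j\eps^jQ_{j+1}$. So the coefficient of $n^{2D}$ in $f_{D,\nu}$ is
\[
\frac{\prod_i\gamma_{\nu_i}}{24^D\,D!\,|\operatorname{Aut}\nu|}.
\]
The degree is exactly $2D$ if and only if these $\gamma_{\nu_i}$ are non-zero. We have not proved that $\gamma_j\ne0$ for all $j$.
\end{Rem}

\begin{Rem}
The quantum KdV operators are polynomial in $c$ and $\eps$. On each graded piece of $\mathbb F$, some linear combination of them has simple spectrum at $c=\eps=0$. Hence the series $E_n(\lambda)$ in \eqref{kdv} converge near the origin and give the actual eigenvalues there.
\end{Rem}

\section{Arbitrary commuting deformations}\label{S4}

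In this section we prove Theorem \ref{general}. Choose densities $h_n\in\mathcal A[[\eps]]$ of $H_n$ which reduce to $S_{(n+1)}$ at $\eps=0$. The operators $D_m=(h_m)_{(0)}$, $m\ge1$, are derivations of the vertex algebra. Since the $H_n$ commute, we have
\[
D_mh_n=\partial j_{n,m}
\]
for some $j_{n,m}\in\mathcal A[[\eps]]$, and therefore the $D_m$ commute with each other.

Let $f_{\lambda\mu}$ be the matrix elements of $f(0)$ in the basis of Lemma \ref{basis}, and let $\langle f\rangle$ be the function $\lambda\mapsto f_{\lambda\lambda}$. Then $\langle h_n\rangle=E_n$. By Lemma \ref{ope},
\begin{equation}\label{Dm}
(D_mf)_{\lambda\mu}=\big(E_m(\mu)-E_m(\lambda)\big)f_{\lambda\mu},\qquad\text{so}\qquad\langle D_mf\rangle=0 .
\end{equation}

\subsection{Factorization}
Consider differential forms in $dt_1,dt_2,\dots$ with coefficients in $\mathcal A[[\eps]]$, allowing infinite sums. The differential is $d=\sum_mdt_m\wedge D_m$. We multiply forms by using the wedge product on the $dt_m$ and the product $f_{(-1)}g$ on the coefficients. Products of closed forms are closed.

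The forms $J_n=\sum_mj_{n,m}dt_m$ are closed. Indeed, $D_lj_{n,m}-D_mj_{n,l}$ is killed by $\partial$, so it is a constant, and this constant is zero by \eqref{Dm}.

The next lemma is a version for differential forms of Zamolodchikov's factorization of $T\bar T$ \cite{Zam,SZ}.

\begin{Lem}\label{fact}
If $\alpha$ and $\beta$ are closed forms, then $\langle\alpha\beta\rangle=\langle\alpha\rangle\wedge\langle\beta\rangle$.
\end{Lem}

\begin{proof}
Let $\mu\ne\lambda$. By Lemma \ref{basis}, the form $\theta=\sum_m(E_m(\mu)-E_m(\lambda))dt_m$ has an invertible coefficient. Closedness and \eqref{Dm} give $\theta\wedge\alpha_{\lambda\mu}=0$ and $\theta\wedge\beta_{\mu\lambda}=0$. So both $\alpha_{\lambda\mu}$ and $\beta_{\mu\lambda}$ are multiples of $\theta$, and their wedge product is zero.

It follows that the $(\lambda,\lambda)$ matrix element of $\alpha(x)\wedge\beta(0)$ is
\[
\sum_\mu e^{(|\mu|-|\lambda|)x}\alpha_{\lambda\mu}\wedge\beta_{\mu\lambda}=\alpha_{\lambda\lambda}\wedge\beta_{\lambda\lambda}.
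\]
By \eqref{OPE}, the constant term of its expansion at $x=0$ is $(\alpha\beta)_{\lambda\lambda}$.
\end{proof}

\subsection{Local fields in the dispersionless limit}

\begin{Lem}\label{span}
Let $\eps=0$ and put $\mathcal K=\sum_mD_m\mathcal A$. Then $j_{n,m}\in\C h_{n+m-1}+\C+\mathcal K$. Moreover, $\mathcal A$ is spanned by $\mathcal K$, the constants, and the coefficients of the forms $J_{n_1}(J_{n_2}(\cdots J_{n_r}))$.
\end{Lem}

\begin{proof}
By the boson-fermion correspondence \cite{Kac}, $\mathcal A$ is the charge zero part of the vertex algebra generated by odd fields with $\zeta(x)\zeta^*(y)\sim(x-y)^{-1}$. Under this identification, $h_n=\no{(\partial^n\zeta)\zeta^*}/n!$.

Write $\mathcal A=\bigoplus_r\mathcal A_r$, where $\mathcal A_r$ is spanned by the states
\[
\no{\partial^{i_1}\zeta\cdots\partial^{i_r}\zeta\,\partial^{k_1}\zeta^*\cdots\partial^{k_r}\zeta^*}.
\]
Send such a state to the antisymmetrization of $\prod_la_l^{i_l}(-b_l)^{k_l}$ in the $a_l$ and in the $b_l$. This identifies $\mathcal A_r$ with $\Delta(a)\Delta(b)\,\mathrm{Sym}(a)\otimes\mathrm{Sym}(b)$. Here $\Delta$ is the Vandermonde determinant and $\mathrm{Sym}$ is the ring of symmetric polynomials in $r$ variables.

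We have $D_m\zeta=\partial^m\zeta/m!$ and $D_m\zeta^*=-(-\partial)^m\zeta^*/m!$. So $D_m$ acts on $\mathcal A_r$ as multiplication by $\sum_l(a_l^m-b_l^m)/m!$, and $D_1=\partial$. These polynomials generate the kernel of the multiplication map $\mathrm{Sym}\otimes\mathrm{Sym}\to\mathrm{Sym}$. Hence setting $b=a$ gives an isomorphism
\[
\mathcal A_r/(\mathcal K\cap\mathcal A_r)\cong\Delta(a)^2\,\mathrm{Sym}(a).
\]
Up to an additive constant, $j_{n,m}$ is the element
\[
j_{n,m}(a,b)=\frac{a^n(a^m-b^m)}{n!\,m!\,(a-b)}
\]
of $\mathcal A_1$. At $b=a$ it is a multiple of $a^{n+m-1}$, which proves the first claim.

By Wick's theorem, the coefficient of $dt_{m_1}\wedge\dots\wedge dt_{m_r}$ in $J_{n_1}(\cdots J_{n_r})$ lies in $\bigoplus_{r'\le r}\mathcal A_{r'}$. Up to sign, its component in $\mathcal A_r$ is the antisymmetrization of $\det\big(j_{n_i,m_k}(a_i,b_i)\big)_{i,k}$.

After setting $b=a$, the antisymmetrization in $b$ produces the determinants $\det\big(j_{n_i,m_k}(a_i,a_{\pi(i)})\big)$, one for each permutation $\pi$. Along a non-trivial cycle of $\pi$, the rows are proportional to the vectors $\big((a_i^{m_k}-a_{\pi(i)}^{m_k})/m_k!\big)_k$, and these vectors sum to zero. So only $\pi=1$ contributes. The result is a non-zero multiple of
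\[
\det(a_i^{n_k})\det(a_i^{m_k-1}).
\]
These products span $\Delta(a)^2\,\mathrm{Sym}(a)$, and the second claim follows by induction on $r$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Let $\mathcal P_M$ be the ring of $\C[[c,\eps]]$-valued functions of $\lambda$ whose coefficients of $\eps^j$, for $j<M$, are polynomials in $c,Q_2,Q_3,\dots$. We prove by induction on $M$ that $\langle f\rangle\in\mathcal P_M$ for all $f\in\mathcal A[[\eps]]$. For $M=0$ there is nothing to prove. Assume the claim for $M$, so that $\langle\eps f\rangle\in\mathcal P_{M+1}$ for all $f$.

Differentiating the eigenvalue equation gives $\partial_\eps E_n=\langle\partial_\eps h_n\rangle\in\mathcal P_M$. At $\eps=0$, the eigenvalue $E_n$ is a coefficient of $e^{cz}W_\lambda(z)$. Hence $E_n\in\mathcal P_{M+1}$.

By the first part of Lemma \ref{span}, the element $j_{n,m}$ is a linear combination of $h_{n+m-1}$, a constant, elements $D_lf_l$, and an element of $\eps\mathcal A[[\eps]]$. So $\langle j_{n,m}\rangle\in\mathcal P_{M+1}$ by \eqref{Dm}. By Lemma \ref{fact}, the same holds for the coefficients of all iterated products of the $J_n$.

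By the second part of Lemma \ref{span}, every $f$ is a linear combination of such coefficients, a constant, elements $D_lf_l$, and an element of $\eps\mathcal A[[\eps]]$. Thus $\langle f\rangle\in\mathcal P_{M+1}$. This completes the induction. Since $E_n=\langle h_n\rangle$, the theorem is proved. \qed

\section{Conclusion}\label{S5}

We have extended the vertex algebra quantization of the dispersionless KdV hierarchy to dispersive hierarchies of any rank, and computed the eigenvalues whenever the underlying CohFT is semisimple. By the Bloch--Okounkov theorem \cite{BO}, Corollary \ref{shifted} also shows that the $q$-bracket of any product of quantum KdV eigenvalues is quasimodular of homogeneous weight. This was conjectured in \cite{IR2}, and was known for a single eigenvalue \cite{IR1}.

The operators diagonalized in \cite[Theorem 1.5]{Wang} are the modes $(h_n)_{(n)}$ of particular densities. Comparing eigenvalues shows that they are triangular linear combinations of $1,\hat H_1,\dots,\hat H_n$ at $c=\eps=0$, once the two bases of Schur polynomials are identified. The operators $\hat H_n$ depend only on the local functionals. This is why they still commute after a dispersive deformation.

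Bethe equations with finitely many roots are known for the ILW-type Hamiltonians of conformal field theory and their $q$-analogues \cite{Lit,FJMM}. The relation of such Hamiltonians to the operators \eqref{BR} is not fully understood. Even in the Benjamin--Ono limit it is the subject of a recent conjecture \cite{BH}. Equation \eqref{bethe} is of a different kind: it has infinitely many roots, and it applies directly to \eqref{BR}. It may be useful for that conjecture.

Three questions remain open here. We have no closed formula for the eigenvectors $\Psi_\bl$ beyond the spectral projectors determined by the eigenvalues. Our method says nothing about non-semisimple CohFTs. Finally, the non-vanishing of the numbers $\gamma_j$ in Remark \ref{degree} is not proved.

\end{document}
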